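\documentclass[12pt]{amsart}
\usepackage{a4wide}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem*{cor}{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vf}{\varphi}
\newcommand{\supp}{\operatorname{supp}}

\title[Rigidity and stability for nonlinear skew-shifts]
{Smooth rigidity and statistical stability\\ for nonlinear skew-shifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study forced circle diffeomorphisms $F(x,y)=(x+\omega,h(x,y))$ of $\T^d\times\T$ with twist, meaning that some iterate is strictly monotone in a base direction. This $C^1$-open class contains the skew-shifts. We prove that a $C^\infty$ or real-analytic map in this class which is uniquely ergodic, or has an ergodic measure with zero Lyapunov exponent, is conjugate in the same regularity to a skew rotation. This holds for every irrational $\omega$ and without any smallness assumption. For Diophantine $\omega$ the map is conjugate to a linear skew-shift. All other maps in the class have strange nonchaotic attractors, and we show that these are statistically stable under $C^1$ perturbations of the map and the frequency. For $(x,y)\mapsto(x+\omega,kx+f(y))$ we obtain an exact identity for the Lyapunov exponent. When $f(y)=y+\eta\sin2\pi y$ and $\eta\ne0$ is small, it yields a single attracting graph with exponent $-\pi^2\eta^2+O(|\eta|^3)$.

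\bigskip
MSC2020: 37C15, 37C40, 37C55, 37C70, 37E30
\end{abstract}
\maketitle

\section{Introduction}

For irrational $\omega$ and an integer $k\neq0$, the skew-shift
$$T_0(x,y)=(x+\omega,kx+y)$$
is the basic parabolic map of $\T^2=\R^2/\Z^2$. It is minimal and uniquely ergodic \cite{Fu}, and nearby orbits separate at a linear rate. Suppose that the rotations in the fibers are replaced by nonlinear circle diffeomorphisms. Which of the resulting maps are still conjugate to a skew-shift, and how regular is the conjugacy? What are the attractors of the other maps, and how do they respond to perturbations? We address these questions for all maps satisfying a twist condition.

\subsubsection{Perturbations of skew-shifts}
Hunt and Ott \cite{HO}, and Kim, Kim, Hunt and Ott \cite{KKHO}, proposed maps such as
\begin{equation}\label{HO}
(x,y)\mapsto(x+\omega,\;x+y+\eta\sin2\pi y)
\end{equation}
as a source of robust strange nonchaotic attractors. Their conclusions about the attractor assume that the Lyapunov exponent is negative, which they observed numerically. Bjerkl\"ov \cite{B} recorded the negativity for small $\eta\ne0$ as an open question. He considered maps $(x+\omega,g(x)+f(y))$, where $\omega$ is Diophantine, $g$ is monotone of degree two and $f$ is a very strong contraction outside a short interval. He proved that they are minimal and have exactly two ergodic measures, carried by an attracting and a repelling graph. His proof is an induction on scales. Related schemes, which also start from strong contraction, appear in \cite{Y,J,R}.

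\subsubsection{Cocycles and rigidity}
Much more is known when the fiber maps are projective, that is, for $SL(2,\R)$ cocycles. Herman \cite{H2} gave examples with non-zero exponent for every frequency. Avila and Krikorian \cite{AK} proved that a smooth or analytic monotonic cocycle with zero exponent is conjugate, in the same class, to a cocycle of rotations. They also proved that the exponent depends smoothly on such a cocycle. Their method is to complexify the base variable and let the matrices act on the unit disc. A general circle diffeomorphism has no such action.

For nonlinear maps, the model of a global rigidity statement is the theorem of Herman and Yoccoz on circle diffeomorphisms \cite{H1,Yo}, in which an arithmetic condition is indispensable. Near a Diophantine skew-shift, a local rigidity theorem for area-preserving maps without periodic points, which need not be skew products, has recently been given in \cite{P}. Our main result is global, and no invariant volume is assumed. It extends the rigidity theorem of \cite{AK} from the projective group to the full group of circle diffeomorphisms.

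\subsection{Main object}
Let $d\ge1$ and $M=\T^d\times\T$. A \emph{forced circle map} is a $C^1$ diffeomorphism
$$F:M\to M,\qquad F(x,y)=(x+\omega,h(x,y)),\qquad h_y=\partial_yh>0 .$$
We use the same letter for a lift of $h$. Thus $h(x,y)=y+k\cdot x+h_0(x,y)$, where $h_0$ is a real function on $M$ and $k\in\Z^d$ is the \emph{degree}. We write $F^n(x,y)=(x+n\omega,h^n(x,y))$ for $n\in\Z$. If $h(x,y)=y+\alpha(x)$, we call $F$ a \emph{skew rotation}.

The Lyapunov exponents of a point $p$ and of an invariant probability measure $\mu$ are
$$\lambda(p)=\lim_{n\to\infty}\frac1n\log\partial_yh^n(p),\qquad \lambda(\mu)=\int\log h_y\,d\mu .$$
An invariant measure is \emph{physical} if it describes the forward time averages of continuous functions for a set of points of positive Lebesgue measure.

\subsection{Assumptions on $h$ and $\omega$}
For $v\in\R^d$, let $\partial_v$ be the derivative in $x$ in the direction $v$. We say that $F$ is \emph{monotone} if $\partial_vh>0$ on $M$ for some $v$. We say that $F$ \emph{has twist} if $F^n$ is monotone for some $n\ge1$. This condition is $C^1$-open, passes to the inverse, and implies $k\neq0$.

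\medskip
\noindent{\bf Example.} The map $(x+\omega,g(x)+f(y))$ is monotone whenever $g$ is $C^1$ with $g'>0$ and $f$ is an orientation preserving $C^1$ diffeomorphism. The projective actions of the monotonic cocycles of \cite{AK} are monotone. By Lemma \ref{contdens} below, every skew rotation with $k\ne0$ and irrational frequency has twist.

\medskip
Here $\omega$ is called \emph{irrational} if $l\cdot\omega\notin\Z$ for all $l\in\Z^d\setminus\{0\}$. It is \emph{Diophantine} if $\operatorname{dist}(l\cdot\omega,\Z)\ge c|l|^{-\tau}$ for some $c,\tau>0$ and all such $l$.

\subsection{Statement of results}

\begin{thm}[Rigidity]\label{T1}
Let $F$ be a $C^\infty$ (respectively real-analytic) forced circle map with twist and irrational frequency. The following are equivalent:
\begin{enumerate}
\item $F$ is uniquely ergodic.
\item $F$ has an ergodic invariant measure with zero Lyapunov exponent.
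\item There is a $C^\infty$ (respectively real-analytic) diffeomorphism $H(x,y)=(x,\Phi(x,y))$ such that $HFH^{-1}$ is a skew rotation.
\end{enumerate}
If $\omega$ is Diophantine, they are also equivalent to:
\begin{enumerate}
\item[(4)] $F$ is $C^\infty$ (respectively analytically) conjugate to $(x,y)\mapsto(x+\omega,y+k\cdot x)$.
\end{enumerate}
\end{thm}

In particular, a smooth map with twist and Diophantine frequency which is topologically conjugate to the skew-shift is smoothly conjugate to it. Under a stronger hypothesis, the twist assumption can be dropped.

\begin{cor}
Let $F$ be any $C^\infty$ or real-analytic forced circle map with irrational frequency and $k\ne0$. If $F$ preserves a probability measure with a continuous density, for instance if it is $C^1$ conjugate to a skew rotation, then (3) holds.
\end{cor}

The first step towards Theorem \ref{T1} needs only one derivative. It also describes the maps for which (1)--(3) fail.

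\begin{thm}\label{T2}
Let $F$ be a $C^1$ forced circle map with twist and irrational frequency. Exactly one of the following holds.
\begin{itemize}
\item[(R)] $F$ is uniquely ergodic. Its invariant measure has zero exponent and a density in $L^2(M)$.
\item[(H)] There are an integer $m\ge1$ and a.e.\ invariant measurable families of $m$-point sets $U(x),S(x)\subset\T$ whose points alternate on the circle. The map has finitely many ergodic measures. Each is either carried by the graph of $U$ and has negative exponent, or is carried by the graph of $S$ and has positive exponent. For a.e.\ $x$ and every $y\notin S(x)$, the forward orbit of $(x,y)$ approaches that of $(x,u)$ exponentially fast for some $u\in U(x)$, and $\lambda(x,y)=\lambda(x,u)<0$.
\end{itemize}
\end{thm}

In both cases the physical measures are exactly the ergodic measures with $\lambda\le0$. In case (H) we denote by $\mu^u$ and $\mu^s$ the invariant measures which are uniformly distributed on $U(x)$ and $S(x)$ in each fiber. The attractor is strange, in the sense that $U$ cannot be chosen continuous. Otherwise the degree $l$ of $x\mapsto\sum_{u\in U(x)}u$ would satisfy $l=l+mk$. We call $F$ \emph{synchronizing} if (H) holds with $m=1$. Then $\mu^u$ and $\mu^s$ are the only ergodic measures, as in \cite{B}.

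Let $\cT$ be the set of all maps as in Theorem \ref{T2}, with the $C^1$ topology. The frequency is allowed to vary.

\begin{thm}[Statistical stability]\label{T3}
\leavevmode
\begin{enumerate}
\item Let $F_n\to F$ in $\cT$, and let $\mu_n$ be a physical measure of $F_n$. Every weak limit point of $(\mu_n)$ is a convex combination of physical measures of $F$. In particular, if $F$ has only one physical measure $\mu$, then $\mu_n\to\mu$ and $\lambda(\mu_n)\to\lambda(\mu)$.
\item The synchronizing maps form an open subset of $\cT$. Every $C^\infty$ map in $\cT$ is a $C^\infty$ limit of synchronizing maps.
\end{enumerate}
\end{thm}

Finally we return to the two-torus. Put $e(t)=e^{2\pi it}$ and $\widehat\mu(l,j)=\int e(-l\cdot x-jy)\,d\mu$.

\begin{thm}\label{T4}
Let $T(x,y)=(x+\omega,kx+f(y))$ on $\T^2$, where $\omega$ is irrational, $k\ge1$, and $f$ is an orientation preserving $C^1$ diffeomorphism other than a rotation. Then (H) holds, and for $\mu=\mu^u$ and $\mu=\mu^s$ we have
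\begin{equation}\label{exact}
|\lambda(\mu)|=m\sum_{j\ge1}\frac1j\Big(|\widehat\mu(0,j)|^2+2\sum_{0<l<kj}|\widehat\mu(-l,j)|^2+|\widehat\mu(-kj,j)|^2\Big).
\end{equation}
Moreover, there are absolute constants $\eta_0,C>0$ with the following property. If $f(y)=y+\eta\sin2\pi y$ and $0<|\eta|\le\eta_0$, then $T$ is synchronizing and $|\lambda(\mu^u)+\pi^2\eta^2|\le C|\eta|^3$.
\end{thm}

\begin{rem}
a) The map (\ref{HO}) thus has a negative exponent almost everywhere, for every irrational $\omega$ and all $0<|\eta|<1/(2\pi)$.

b) Suppose that $f$ is the M\"obius map $\zeta\mapsto(\zeta+b)/(1+\bar b\zeta)$ in the variable $\zeta=e(y)$. Then the attracting graph is an inner function of $e(x)$, with a zero of order $k$ at the origin and a leading coefficient of modulus $|b|$. The sum in (\ref{exact}) becomes $\sum_j|b|^{2j}/j=-\log(1-|b|^2)$, the value in Herman's example \cite{H2}.

c) We do not prove minimality in case (H), nor that the physical measure is always unique. Also, our maps are $C^1$, whereas \cite{B} allows Lipschitz maps.
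\end{rem}

\subsection{Outline of the paper}
All the proofs start from one identity, derived in Section 2. Two orbits lying over base points $x$ and $x+\delta v$ pass each other at the average rate $(k\cdot v)\delta$. This is a form of the variation of the fibered rotation number considered in \cite{AK}. For a monotone map all passages have the same sign.

In Section 3 we use the identity to compute the $L^2$ norms of projections of an invariant measure. The link between such norms and the mass of pairs of points in a cone is borrowed from geometric measure theory \cite{MO,CT}. There is an additional term coming from the diagonal, and the main point is to compute it exactly. It vanishes when the exponent does. This takes the place of Kotani theory in \cite{AK}.

In Section 4 we prove Theorems \ref{T1} and \ref{T2}, assuming that invariant $L^2$ densities are as regular as the map. This regularity is proved in Section 5, by a second use of the same identity. Sections 6 and 7 contain the proofs of Theorems \ref{T3} and \ref{T4}. Two lemmas from analysis are proved in Section 8.

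\section{Preliminaries}

In this section and the next, $F$ is $C^1$. The frequency is arbitrary unless stated otherwise, because rational frequencies are needed in Section 6.

\subsection{Some notations}
We call a probability measure $\mu$ \emph{admissible} if it is $F$-invariant and projects to Lebesgue measure on $\T^d$. For irrational $\omega$, every invariant probability measure is admissible. The fiber measures $\mu_x$ satisfy $h(x,\cdot)_*\mu_x=\mu_{x+\omega}$ for a.e.\ $x$. Hence
$$\theta(x,y)=\mu_x(\{y\})$$
is an invariant function. By Birkhoff's theorem, $\lambda(p)$ exists $\mu$-a.e., and the exponent of $p$ for $F^{-1}$ is $-\lambda(p)$.

By \emph{recurrence} we mean the following form of Poincar\'e's theorem. If a map preserves a finite measure and $\vf$ is a measurable real function, then for a.e.\ $p$ the value $\vf(p)$ is a limit point of the values of $\vf$ along the forward orbit of $p$.

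We fix $v\in\R^d$ and put
$$\kappa=k\cdot v,\qquad a=\frac{\partial_vh}{h_y},\qquad D_n=\partial_yh^n\quad(n\in\Z).$$
The chain rule gives
\begin{equation}\label{an}
a_n:=\frac{\partial_vh^n}{D_n}=\sum_{j=0}^{n-1}\frac{a\circ F^j}{D_j},\qquad n\ge1 .
\end{equation}
For $p=(x,y)$ we define $\gamma(p,\delta)$, using lifts, by $h(x+\delta v,\gamma(p,\delta))=h(x,y)$. Then
\begin{equation}\label{gamma}
\gamma(p,0)=y,\qquad \partial_\delta\gamma=-a(x+\delta v,\gamma).
\end{equation}

\subsection{Counting passages}
Let $\mu,\mu'$ be admissible and $\delta\in\R$. On pairs $p=(x,y)$, $p'=(x+\delta v,y')$ we consider the probability measure
$$d\PP_\delta=d\mu_x(y)\,d\mu'_{x+\delta v}(y')\,dx ,$$
with expectation $\E_\delta$. It is invariant under $F\times F$. Put
$$N_\delta=\lfloor h(p')-h(p)\rfloor-\lfloor y'-y\rfloor=\lfloor y'-\gamma(p,\delta)\rfloor-\lfloor y'-y\rfloor .$$
This integer does not depend on the lifts of $x,y,y'$. It is the number of points of $y'+\Z$ in $[\gamma,y)$ if $\gamma\le y$, and minus the number of such points in $[y,\gamma)$ otherwise.

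\begin{lemma}\label{cross}
We have $\E_\delta N_\delta=\kappa\delta$ for every $\delta\in\R$. In particular, if $\mu'$ has a density $\psi$, then
\begin{equation}\label{crossdens}
\int_M\int_{\gamma(p,\delta)}^{y}\psi(x+\delta v,y')\,dy'\,d\mu(p)=\kappa\delta .
\end{equation}
\end{lemma}

\begin{proof}
Writing $\{\cdot\}$ for the fractional part, we have
$$N_\delta=\kappa\delta+h_0(p')-h_0(p)+\{y'-y\}-\{h(p')-h(p)\}.$$
The last two terms have the same expectation, by invariance. So $\E_\delta N_\delta=\kappa\delta+\int h_0\,d\mu'-\int h_0\,d\mu$. Since $N_0\equiv0$, the two integrals are equal.
\end{proof}

\begin{lemma}\label{contdens}
Let $\omega$ be irrational and $\kappa>0$. If $F$ preserves a probability measure with a continuous density $\psi$, then $\psi>0$ everywhere, and $\partial_vh^n>0$ for all large $n$.
\end{lemma}

\begin{proof}
Divide (\ref{crossdens}) by $\delta$ and let $\delta\to0$. This gives $\int a\psi\,d\mu=\kappa$ for every invariant probability measure $\mu$. Since $(\psi\circ F^j)D_j=\psi$, the zero set of $\psi$ is compact and invariant. It carries no invariant measure, so it is empty. Moreover, the Birkhoff averages of $a\psi$ converge uniformly to $\kappa$. By (\ref{an}) we have $\psi a_n=\sum_{j<n}(a\psi)\circ F^j$, which is therefore positive for large $n$.
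\end{proof}

\subsection{Points with non-zero exponent}
The next lemma is standard; compare \cite{LJ,RW}.

\begin{lemma}\label{atoms}
Let $\mu$ be admissible, and write $p=(x,y)$.
\begin{enumerate}
\item If $\lambda(p)<0$, then $y$ lies in an open interval $J$ such that $|h^n(x,J)|\to0$ as $n\to\infty$.
\item For $\mu$-a.e.\ $p$ with $\lambda(p)\ne0$, the point $y$ is isolated in $\supp\mu_x$. In particular $\theta(p)>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take $0<\ve<|\lambda(p)|$. Choose $r>0$ such that $\log h_y$ varies by at most $\ve$ on vertical segments of length $r$. As long as the earlier images of $J$ have length at most $r$, we have $|h^n(x,J)|\le|J|D_n(p)e^{\ve n}$. Since $D_n(p)e^{\ve n}\to0$, this holds for all $n$ if $J$ is short enough.

(2) Passing to $F^{-1}$ if necessary, we consider points with $\lambda(p)<0$. Put $\vf_\ve(p)=\mu_x([y-\ve,y+\ve])$. By (1), $\vf_\ve(F^np)\ge\mu_x(J)$ for all large $n$. By recurrence, for a.e.\ $p$ we have $\vf_\ve(p)\ge\mu_x(J)$ for all rational $\ve>0$. Hence $\mu_x(\{y\})=\mu_x(J)$. Finally, $y\in\supp\mu_x$ for a.e.\ $p$.
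\end{proof}

\section{Some formulae}

In this section $\partial_vh>0$. Then $a>0$ and $\kappa>0$, and $N_\delta$ has the sign of $\delta$. Lemma \ref{cross} becomes
\begin{equation}\label{abs}
\E_\delta|N_\delta|=\kappa|\delta| .
\end{equation}
We fix an admissible $\mu$ and take $\mu'=\mu$. We denote by $z$ and $z_1$ the representatives of $y'-y$ and $h(p')-h(p)$ in $(-\frac12,\frac12]$. There is a constant $K\geq1$ such that
\begin{equation}\label{lip}
|z_1|\le K(|z|+|\delta|),\qquad |z|\le K(|z_1|+|\delta|).
\end{equation}
Moreover, uniformly in $p$,
\begin{equation}\label{lin}
z_1=h_y(p)\big(z+a(p)\delta\big)+o(|z|+|\delta|).
\end{equation}

\subsection{The slope of an invariant measure}
On the set $\{\lambda\ne0\}$ we define
$$\sigma=\sum_{j<0}\frac{a\circ F^j}{D_j}>0\quad\text{if }\lambda<0,\qquad
\sigma=-\sum_{j\ge0}\frac{a\circ F^j}{D_j}=-\lim_{n\to\infty}a_n<-a\quad\text{if }\lambda>0 .$$
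These series converge $\mu$-a.e., and $\sigma\circ F=h_y(\sigma+a)$. They are analogues of the Green bundles of a twist map. Replacing $F$ by a positive iterate does not change $\sigma$.

\begin{lemma}\label{slope}
For every continuous $\Psi:M\times\R\to\R$ with compact support,
$$\lim_{\delta\to0}\E_\delta\Psi(p,z/\delta)=\int_{\{\lambda\ne0\}}\Psi(p,\sigma(p))\,\theta(p)\,d\mu(p).$$
\end{lemma}

\begin{proof}
Let $\delta\to0$ along a sequence for which the law of $(p,z/\delta)$ converges vaguely to a measure $\Pi$ on $M\times\R$. It suffices to identify $\Pi$. Its projection to $M$ has the form $\theta'\mu$ with $0\le\theta'\le1$. By (\ref{lip}) and (\ref{lin}), $\Pi$ is invariant under the homeomorphism
$$(p,s)\mapsto(Fp,s_1),\qquad s_1=h_y(p)(s+a(p)).$$
In particular, $\theta'$ is an invariant function.

\smallskip
\emph{Step 1: $\Pi$-a.e.\ we have $\lambda(p)\ne0$ and $s=\sigma(p)$.}
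The set $\{s\ge0\}$ is mapped into $\{s>0\}$. Since $\Pi$ is finite, it follows that $s$ is non-zero and of constant sign along almost every orbit. Hence
\begin{equation}\label{cobound}
\log|s_1|-\log|s|=\log h_y+\log(1+a/s),
\end{equation}
and the last term is non-zero and has the sign of $s$. Its Birkhoff averages therefore have a non-zero, possibly infinite, limit a.e. By (\ref{cobound}) and recurrence of $\log|s|$, this limit is $-\lambda(p)$. So $\lambda(p)\ne0$ a.e. Along an orbit, $s-\sigma(p)$ is multiplied by $D_n(p)$, which tends to $0$ or $\infty$. By recurrence, $s=\sigma(p)$ a.e.

\smallskip
\emph{Step 2: $\theta'=\theta$ a.e.\ on $\{\lambda\ne0\}$.}
Let $\zeta$ be a bounded measurable function on $M$. The point $p$ has law $\mu$ for every $\delta$. Approximating $\zeta$ in $L^1(\mu)$ by continuous functions, we get
$$\E_\delta[\zeta(p)\vf(z/\delta)]\to\int\zeta(p)\vf(s)\,d\Pi\qquad\text{for }\vf\in C_c(\R).$$
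We also have
$$\E_\delta[\zeta(p)\vf(z)]\to\E_0[\zeta(p)\vf(z)]\qquad\text{for }\vf\in C(\T).$$
Indeed, for $\vf(z)=e(jz)$ this follows from the continuity of translations in $L^1(\T^d)$, and the general case follows by uniform approximation. Under $\PP_0$, the conditional probability of $z=0$ given $p$ is $\theta(p)$. Thus the events $\Omega_R=\{R|\delta|<|z|<1/R\}$ satisfy
\begin{equation}\label{meso}
\lim_{R\to\infty}\lim_{\delta\to0}\E_\delta[\zeta(p)1_{\Omega_R}]=\int\zeta\,(\theta-\theta')\,d\mu .
\end{equation}
Here and below $R$ avoids a countable set, so that the inner limits exist.

For $R\ge2K$ and $0<|\delta|<R^{-2}$, put
$$L(z)=\log\min\big(\max(|z|,R|\delta|),1/R\big),\qquad \Gamma=L(z_1)-L(z).$$
By (\ref{lip}), $|\Gamma|\le\log2K$ everywhere and $\Gamma=0$ outside $\Omega_{R/(2K)}$. On $\Omega_{2KR}$ we have $\Gamma=\log|z_1/z|$. By (\ref{lin}), this equals $\log h_y(p)+o(1)$ uniformly as $R\to\infty$. By (\ref{meso}) with $\zeta=1$, the probability of $\Omega_{R/(2K)}\setminus\Omega_{2KR}$ tends to zero in the double limit.

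Now take the bounded invariant function $\zeta=\lambda\cdot(\theta-\theta')$. Since $\PP_\delta$ is invariant, $\E_\delta[\zeta(p)\Gamma]=0$. Passing to the double limit, and using (\ref{meso}) for $\zeta\log h_y$, we obtain
$$0=\int\lambda\,(\theta-\theta')^2\log h_y\,d\mu=\int\lambda^2(\theta-\theta')^2\,d\mu .$$
The last equality is Birkhoff's theorem. This proves Step 2 and the lemma.
\end{proof}

\subsection{A formula for projections}
For $r>0$ let $W_r(t)=r^{-1}\max(1-|t|/r,0)$. The Fourier transform of $W_r$ is $w(r\xi)$, where
$$w(\xi)=\Big(\frac{\sin\pi\xi}{\pi\xi}\Big)^2 .$$
For a finite measure $\nu$ on $M$ and a function $\beta\ge0$ on $\R$, define
$$\cE_r(\nu,\beta)=\sum_{l\in\Z^d,\,j\in\Z}|\widehat\nu(l,j)|^2\int\beta(s)\,w\big(r(l\cdot v+js)\big)\,ds\in[0,\infty].$$
In words, we average $\nu$ over the translations by $t(v,s)$, $0\le t\le r$, take the squared $L^2$ norm, and integrate over the slope $s$. By Fatou's lemma, $\cE_r(\nu,\beta)$ is lower semicontinuous in $\nu$ for the weak topology.

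\begin{prop}\label{proj}
Let $\chi:M\to[0,1]$ be continuous, and let $c,r>0$ satisfy
\begin{equation}\label{cone}
|\gamma(p,\delta)-y|\ge c|\delta|\qquad\text{for }p\in\supp\chi,\ |\delta|\le r .
\end{equation}
Let $\beta:\R\to[0,1]$ be continuous, with compact support in $(-c,0)$. Then
\begin{equation}\label{projeq}
\cE_r(\chi\mu,\beta)=\frac1r\int_{\{\lambda\ne0\}}\theta\chi^2\Big(\int\frac{\beta(s)\,ds}{|s-\sigma|}\Big)d\mu+I ,
\end{equation}
where
$$I=\int\frac{W_r(\delta)}{|\delta|}\,\E_\delta\Big[\chi(p)\chi(p')\sum_{n\in\Z}\beta\Big(\frac{z+n}{\delta}\Big)\Big]d\delta\in[0,\kappa].$$
\end{prop}

\begin{proof}
Let $p\in\supp\chi$ and $0<|\delta|\le r$. If $(z+n)/\delta\in(-c,0)$, then $y+z+n$ lies strictly between $y$ and $\gamma(p,\delta)$. Hence
\begin{equation}\label{dom}
\chi(p)\sum_n1_{(-c,0)}\Big(\frac{z+n}\delta\Big)\le|N_\delta| .
\end{equation}
Together with (\ref{abs}), this gives $I\le\kappa$.

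Put $\nu=\chi\mu$ and let $\ve>0$. We have $\sum_nW_\ve(t+n)=\sum_jw(\ve j)e(jt)$. Parseval's identity for the bounded functions $x\mapsto\int\chi(x,y)e(-jy)\,d\mu_x(y)$ gives
$$\sum_{l,j}|\widehat\nu(l,j)|^2w(\ve j)\,e\big(\delta(l\cdot v+js)\big)=\E_\delta\Big[\chi(p)\chi(p')\sum_nW_\ve(z+n-s\delta)\Big],$$
and the series converges absolutely. We multiply by $W_r(\delta)\beta(s)$, integrate in $\delta$ and $s$, and let $\ve\to0$. Since $0\le w(\ve j)\le1$ and $w(\ve j)\to1$, the left side tends to $\cE_r(\nu,\beta)$.

Choose $\rho>0$ with $\supp\beta\subset(-c+\rho,-\rho)$. We split the integral on the right side at $|\delta|=\ve/\rho$. For $|\delta|\ge\ve/\rho$ we have
$$\int\beta(s)W_\ve(z+n-s\delta)\,ds=\frac1{|\delta|}(\beta*W_{\ve/|\delta|})\Big(\frac{z+n}\delta\Big)\le\frac1{|\delta|}1_{(-c,0)}\Big(\frac{z+n}\delta\Big).$$
By (\ref{dom}), (\ref{abs}) and dominated convergence, this part tends to $I$.

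For $|\delta|<\ve/\rho$ and small $\ve$, only $n=0$ and $z=O(\ve)$ contribute. Thus $\chi(p')=\chi(p)+o(1)$. After the substitution $\delta=t\ve$, this part equals
$$\int_{-1/\rho}^{1/\rho}W_r(t\ve)\,\E_{t\ve}\Big[\chi(p)^2\int\beta(s)\,W_1\Big(t\Big(\frac z{t\ve}-s\Big)\Big)ds\Big]dt+o(1).$$
Lemma \ref{slope} applies for each $t\ne0$. By bounded convergence, the limit is
$$\frac1r\int_{\{\lambda\ne0\}}\theta\chi^2\int\beta(s)\int_{-1/\rho}^{1/\rho}W_1\big(t(\sigma-s)\big)\,dt\,ds\,d\mu .$$
On $\supp\chi$ we have $a\ge c$ by (\ref{cone}), and so $\sigma\notin[-c,0]$. Hence $|\sigma-s|\ge\rho$ for $s\in\supp\beta$, and the innermost integral equals $1/|\sigma-s|$.
\end{proof}

\section{Proof of Theorems 1 and 2 (assuming regularity of the density)}

\begin{proof}[Proof of Theorem \ref{T2}]
The two cases clearly exclude each other. Assume first that $\partial_vh>0$.

\smallskip
\emph{Case 1: some ergodic measure $\mu$ has zero exponent.}
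By (\ref{gamma}), condition (\ref{cone}) holds with $\chi=1$, $c=\min a$ and every $r$. Proposition \ref{proj} gives $\cE_r(\mu,\beta)\le\kappa$. Letting $r\to0$, we get from Fatou's lemma that
$$\Big(\int\beta\,ds\Big)\sum_{l,j}|\widehat\mu(l,j)|^2\le\kappa .$$
So $\mu$ has a density $\psi\in L^2(M)$.

Uniqueness follows by Furstenberg's argument \cite{Fu}. Put $\Phi(x,y)=\int_0^y\psi(x,t)\,dt$. For a.e.\ $x$, the difference $\Phi(F(x,y))-\Phi(x,y)$ does not depend on $y$. Hence the maps
$$\tau_t(x,y)=\big(x,\min\{y':\Phi(x,y')=\Phi(x,y)+t\}\big)$$
commute with $F$ over a.e.\ $x$. If $\nu$ is an invariant probability measure, then so is $(\tau_t)_*\nu$, and $\int_0^1(\tau_t)_*\nu\,dt=\mu$. Since $\mu$ is ergodic, $(\tau_t)_*\nu=\mu$ for a.e.\ $t$. Therefore $\Phi(x,\cdot)$ sends $\nu_x$, as well as $\mu_x$, to Lebesgue measure on $\T$. This monotone map is injective outside the preimage of a countable set. So $\nu=\mu$, and (R) holds.

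\smallskip
\emph{Case 2: all ergodic measures have non-zero exponent.}
Then $\lambda\ne0$ a.e.\ for every invariant $\mu$. The cardinality of $\supp\mu_x$ is a.e.\ constant, and we claim that it is finite. Otherwise, move each point $(x,y)$ in the positive direction to the first accumulation point of $\supp\mu_x$. This map commutes with $F$, so it sends $\mu$ to an invariant measure $\nu$. Then $(\mu+\nu)/2$ violates Lemma \ref{atoms}(2).

Distinct ergodic measures are mutually singular, so their finite fiber supports are a.e.\ disjoint. If there were infinitely many ergodic measures $\mu_i$, the claim would fail for $\sum2^{-i}\mu_i$. So there are finitely many. Let $U(x)$ and $S(x)$ be the unions of the fiber supports of those with negative and positive exponent, respectively. Every invariant measure is carried by the graph of $U\cup S$.

We lift these sets to $\R$. The following statements hold for a.e.\ $x$. Given $u\in U(x)$, let $u^+$ be the next point of $U(x)\cup S(x)$, and put
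$$u^*=\sup\{y\ge u:\ h^n(x,y)-h^n(x,u)\to0\}.$$
Lemma \ref{atoms}(1) gives $u^*>u$. By recurrence of $u^+-u$, the lengths of the images of $[u,u^+]$ do not tend to zero. Hence $u^*\le u^+$. The map $(x,u)\mapsto(x,u^*)$ commutes with $F$, so it sends invariant measures to invariant measures. Thus $u^*\in U(x)\cup S(x)$, and $u^*=u^+$. If $u^+$ belonged to $U(x)$, Lemma \ref{atoms}(1) would now show that the images of $[u,u^+]$ shrink to zero. So $u^+\in S(x)$.

The same argument applies to the left of $u$, and to $F^{-1}$. Hence the points of $U(x)$ and $S(x)$ alternate, and the orbit of each $y\notin S(x)$ approaches that of some $u\in U(x)$. Since $\log h_y$ is uniformly continuous, the two orbits have the same exponent, and their distance is at most $D_n(x,u)e^{o(n)}$. Thus (H) holds.

\smallskip
In general, we apply the above to a monotone iterate $F^n$. If $F^n$ satisfies (R), its unique invariant measure is $F$-invariant. If $F^n$ satisfies (H), then $F$ permutes the ergodic measures of $F^n$ and preserves their exponents. So $U$ and $S$ are $F$-invariant, and the ergodic measures of $F$ are the averages over the cycles of this permutation. In either case the statement passes to $F$.
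\end{proof}

The main step in the proof of Theorem \ref{T1} is the following proposition, which is proved in Section 5.

\begin{prop}\label{reg}
Let $F$ be a monotone $C^\infty$ (respectively real-analytic) forced circle map. If an admissible measure has a density $\psi\in L^2(M)$, then $\psi$ is $C^\infty$ (respectively real-analytic).
\end{prop}

\begin{proof}[Proof of Theorem \ref{T1}]
By Theorem \ref{T2}, each of (1) and (2) is equivalent to (R). If (3) holds, all exponents vanish, so (2) holds.

Assume (R). Proposition \ref{reg}, applied to a monotone iterate, shows that the invariant density $\psi$ is as regular as $F$. By Lemma \ref{contdens} it is positive. Also $\int_0^1\psi(x,y)\,dy=1$ for every $x$. Hence $\Phi(x,y)=\int_0^y\psi(x,t)\,dt$ defines a diffeomorphism $H$ of the required regularity. Since $(\psi\circ F)h_y=\psi$, the fiber maps of $HFH^{-1}$ have derivative one. Thus
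$$HFH^{-1}(x,y)=(x+\omega,\;y+k\cdot x+\alpha_0(x))$$
for a function $\alpha_0:\T^d\to\R$. This is (3).

If $\omega$ is Diophantine, Fourier series give $\alpha_0(x)=\vf(x+\omega)-\vf(x)+\text{const}$, with $\vf$ smooth or analytic as $\alpha_0$ is. The change of variables $y\mapsto y-\vf(x)$ makes $\alpha_0$ constant. Since $k\ne0$, a translation in $x$ removes the constant. So (3) implies (4). Finally, (4) implies (1), because the skew-shift is uniquely ergodic.
\end{proof}

\begin{proof}[Proof of the Corollary]
By Lemma \ref{contdens} with $v=k$, the map has twist and the density $\psi$ is positive. Then $\log D_n=\log\psi-\log\psi\circ F^n$ is bounded, so condition (2) of Theorem \ref{T1} holds.
\end{proof}

\section{Regularity of the density}

A function on the line whose autocorrelation is smooth at the origin is itself smooth. We shall read (\ref{crossdens}) as the statement that an average of weighted autocorrelations of $\psi$, taken along a family of flows, is constant. Lemma \ref{garding} deals with the weights.

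\begin{proof}[Proof of Proposition \ref{reg}]
Fix $v$ with $\partial_vh>0$. Norms and scalar products are those of $L^2(M)$.

\smallskip
\emph{Step 1: rewriting the identity.}
For $s\in[0,1]$ consider the vector field
$$V_s=\partial_v-s\,a\,\partial_y ,$$
with flow $\Theta_s^t(p)=(x+tv,\gamma^s(p,t))$. We have $\gamma^0(p,t)=y$, and $\gamma^1=\gamma$ by (\ref{gamma}). Differentiating the equation $\partial_t\gamma^s=-s\,a(x+tv,\gamma^s)$ in $s$ and solving the resulting linear equation, we find
$$-\frac{\partial_s\gamma^s(p,t)}{t}=\int_0^1a(\Theta_s^{ut}p)\exp\Big(-s\int_{ut}^t\partial_ya(\Theta_s^{t'}p)\,dt'\Big)du .$$
The right side is positive. It is smooth (respectively analytic) in $(s,t,p)$, also at $t=0$. The same is then true of
$$q^s(t,p)=-\frac{\partial_s\gamma^s(p,t)}{t}\,\big(\det D\Theta_s^t(p)\big)^{-1/2}.$$
Let $\cU_s^t\vf=(\det D\Theta_s^t)^{1/2}\,\vf\circ\Theta_s^t$. This is a strongly continuous unitary group, with generator $L_s=V_s+\frac12\operatorname{div}V_s$. Put
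$$B_s(t)=\langle q^s(t,\cdot)\psi,\ \cU_s^t\psi\rangle .$$
In (\ref{crossdens}) we take $d\mu=\psi\,dp$ and $\delta=t\ne0$, and we substitute $y'=\gamma^s(p,t)$. After division by $t$ we obtain
\begin{equation}\label{const}
\int_0^1B_s(t)\,ds=\kappa .
\end{equation}
By continuity, this also holds at $t=0$.

\smallskip
\emph{Step 2: derivatives along the flows.}
Let $c>0$ be a lower bound for $q^s(t,p)$ on $s\in[0,1]$, $|t|\le1$, $p\in M$. For every $n\ge1$ there is $A_n\geq1$ such that, on this set,
$$|V_s^i\partial_t^jq^s|\le c\,A_n^{i+j}\,i!\,j!\qquad\text{for }1\le i+j\le2n .$$
In the analytic case, $A_n$ can be chosen independent of $n$. This follows from Cauchy's estimates for the analytic function $(s,t,t',p)\mapsto q^s(t,\Theta_s^{t'}p)$.

Let $0<\tau\le1/n$ and $\nabla_s=(\cU_s^\tau-1)/\tau$. We apply Lemma \ref{garding} to each $B_s$ and integrate in $s$. By (\ref{const}), the left sides integrate to zero. Hence
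$$\int_0^1\|\nabla_s^n\psi\|^2ds\le(12nA_n)^{2n}\|\psi\|^2 .$$
As $\tau\to0$, we have $\nabla_s^n\psi\to L_s^n\psi$ in the sense of distributions. By Fatou's lemma,
$$\int_0^1\|L_s^n\psi\|^2ds\le(12nA_n)^{2n}\|\psi\|^2 ,$$
where a distribution outside $L^2$ has norm $\infty$. We divide by $(24nA_n)^{2n}$ and sum over $n$. It follows that for a.e.\ $s$ there is $C_s<\infty$ such that
\begin{equation}\label{iter}
\|L_s^n\psi\|\le C_s(24nA_n)^n\qquad\text{for all }n\ge1 .
\end{equation}

\smallskip
\emph{Step 3: conclusion.}
Choose two values of $s$ for which (\ref{iter}) holds. Since $a>0$, the corresponding fields span the same plane as $\partial_v$ and $\partial_y$ at every point. The condition $\partial_vh>0$ is open in $v$, so we can do this for $d$ linearly independent vectors $v$. We obtain finitely many vector fields which span every tangent space and satisfy (\ref{iter}). Lemma \ref{joint} finishes the proof.
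\end{proof}

\section{Proof of Theorem 3}

Attracting measures have positive slope $\sigma$, and repelling measures have negative slope. We use Proposition \ref{proj} to show that this sign cannot change in a weak limit.

\begin{prop}\label{closed}
Let $F_n\to F$ in $C^1$, where $F$ has twist and all frequencies are arbitrary. Let $\mu_n$ be admissible for $F_n$, and suppose that $\mu_n\to\mu$ weakly. If the exponent of $F_n$ is $\le0$ at $\mu_n$-a.e.\ point for every $n$, then the exponent of $F$ is $\le0$ at $\mu$-a.e.\ point. The same holds with $\ge0$ in place of $\le0$.
\end{prop}

\begin{proof}
The second statement follows from the first by passing to inverses. Passing to an iterate and discarding finitely many $n$, we may assume that all maps have the same degree and are monotone in the same direction $v$. The measure $\mu$ is admissible for $F$. Below, $a_N,\lambda,\theta,\sigma$ refer to $F$ and $\mu$.

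Fix $N\ge1$ and $c>0$. Let $\chi:M\to[0,1]$ be continuous with support in the open set $\{a_N>c\}$, and let $\beta$ be as in Proposition \ref{proj}. We use (\ref{gamma}) for the $N$th iterates. It shows that there is $r_0>0$ such that (\ref{cone}) holds for all $r\le r_0$, both for $F^N$ and for $F_n^N$ with $n$ large. The slope of $\mu_n$ is positive wherever it is defined. So (\ref{projeq}) gives
$$r\,\cE_r(\chi\mu_n,\beta)\le\int\chi^2d\mu_n\int\frac{\beta(s)}{|s|}\,ds+rN\kappa .$$
By lower semicontinuity, the same inequality holds for $\mu$. We now use (\ref{projeq}) for $F^N$ and $\mu$ as a lower bound, and let $r\to0$. This gives
$$\int_{\{\lambda>0\}}\theta\chi^2\Big(\int\frac{\beta(s)\,ds}{|s-\sigma|}\Big)d\mu\le\int\chi^2d\mu\int\frac{\beta(s)}{|s|}\,ds .$$
Let $\beta$ increase to the indicator function of $(-c,-c/2)$. The function $\chi$ and the integer $N$ are arbitrary, and $a_N$ increases to $|\sigma|$ on $\{\lambda>0\}$. We conclude that
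$$\theta\log\frac{|\sigma|-c/2}{|\sigma|-c}\le\log2\qquad\mu\text{-a.e.\ on }\{\lambda>0,\ |\sigma|>c\}.$$
For a.e.\ $p$ with $\lambda(p)>0$, this holds for all rational $c\in(0,|\sigma(p)|)$. Letting $c$ increase to the finite number $|\sigma(p)|$, we get $\theta(p)=0$. By Lemma \ref{atoms}(2), $\mu\{\lambda>0\}=0$.
\end{proof}

\begin{lemma}\label{sync}
Let $F_n\in\cT$ converge in $C^1$ to a map $F$ with twist and arbitrary frequency. Suppose that there are a set $X\subset\T^d$ of positive measure and measurable functions $u,s:X\to\T$, with $u(x)\ne s(x)$, such that every $F$-admissible $\mu$ satisfies the following:
\begin{itemize}
\item if $\lambda\le0$ $\mu$-a.e., then $\mu_x$ is the point mass at $u(x)$ for a.e.\ $x\in X$;
\item if $\lambda\ge0$ $\mu$-a.e., then $\mu_x$ is the point mass at $s(x)$ for a.e.\ $x\in X$.
\end{itemize}
Then $F_n$ is synchronizing for all large $n$.
\end{lemma}

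\begin{proof}
Suppose that infinitely many $F_n$ satisfy (R). By Proposition \ref{closed}, a limit of their invariant measures has $\lambda=0$ a.e. This contradicts $u\ne s$. So $F_n$ satisfies (H) for large $n$, with sets $U_n,S_n$ of cardinality $m_n$ and measures $\mu_n^u,\mu_n^s$.

Shrinking $X$, we may assume that $u(X)\subset J^u$ and $s(X)\subset J^s$ for two disjoint open arcs $J^u,J^s$. By Proposition \ref{closed}, every limit point of $(\mu_n^u)$ gives mass $|X|$ to $X\times J^u$. All these measures project to Lebesgue measure, so approximating $X$ by open sets gives $\mu_n^u(X\times J^u)\to|X|$. Likewise $\mu_n^s(X\times J^s)\to|X|$.

Hence, for large $n$, there is a set of $x$ of positive measure for which $J^u$ contains more than $\frac34m_n$ points of $U_n(x)$ and fewer than $\frac14m_n$ points of $S_n(x)$. These points alternate, so $\frac34m_n-1<\frac14m_n$. Thus $m_n=1$.
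\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
(1) By Proposition \ref{closed}, the ergodic components of a limit point have exponent $\le0$. By Theorem \ref{T2}, they are physical. The statement on exponents follows, because the functions $\log h_y$ converge uniformly.

(2) Openness is Lemma \ref{sync} with $X=\T^d$.

For density, let $F\in\cT$ be $C^\infty$. Since twist is an open condition, we may first replace $\omega$ by a nearby element of $\T^d$ of finite order $Q$. Consider the lifts $g_x=h^Q(x,\cdot)$, $x\in\R^d$. The continuous function $x\mapsto\max_y(g_x(y)-y)$ differs from $Qk\cdot x$ by a bounded amount. So it vanishes at some $x_0$. Let $y_0$ be a point where this maximum is attained, and put
$$\widetilde g(y)=g_{x_0}(y)-\ve\sin^2\pi(y-y_0)+\ve',\qquad0<\ve'\ll\ve\ll1 .$$
The circle diffeomorphism $\widetilde g$ has exactly two fixed points, and both are hyperbolic.

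Fix a smooth function $\xi:\T^d\to[0,1]$ which equals $1$ at $x_0$ and $0$ at the other points of its finite orbit. We replace $h(x,\cdot)$ by
$$h(x,\cdot)\circ\big(\mathrm{id}+\xi(x)(g_{x_0}^{-1}\circ\widetilde g-\mathrm{id})\big).$$
This is a $C^\infty$-small perturbation, and after it the return map to the fiber over $x_0$ is $\widetilde g$. For $x$ in a neighborhood $X$ of $x_0$, the return map then has exactly two fixed points: a hyperbolic sink $u(x)$ and a hyperbolic source $s(x)$. Its invariant measures are carried by these two points. So the hypothesis of Lemma \ref{sync} holds. Replacing $\omega$ by any sufficiently close irrational frequency gives a synchronizing map.
\end{proof}

\section{Proof of Theorem 4}

\subsection{The identity}
Let $\mu$ be any $T$-invariant probability measure. We apply Section 3 to
$$F(x,y)=T^{-1}(x,y)=\big(x-\omega,\ f^{-1}(y-kx+k\omega)\big),\qquad v=-1 .$$
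Then $a\equiv k=\kappa$ and $\gamma(p,\delta)=y-k\delta$. So (\ref{cone}) holds with $\chi=1$, $c=k$ and every $r$. We let $\beta$ increase to $1_{(-k,0)}$ in (\ref{projeq}).

The inner integral in (\ref{projeq}) tends to $|\log(1+k/\sigma)|$. The sign of $\log(1+k/\sigma)$ is constant along orbits. By (\ref{cobound}) with $s=\sigma$ and recurrence, the Birkhoff average of $|\log(1+k/\sigma)|$ is $|\lambda|$. Since $\theta$ is invariant, the first term in (\ref{projeq}) tends to $r^{-1}\int\theta|\lambda|\,d\mu$. The term $I$ increases to a number $I_r\le k$. In $\cE_r$, the terms with $j=0$ contribute exactly $k$, and the terms with indices $\pm(l,j)$ are equal. Thus
\begin{equation}\label{flux}
2\sum_{j\ge1}\sum_{l\in\Z}\frac{|\widehat\mu(l,j)|^2}{j}\int_{rl}^{r(l+kj)}w(\xi)\,d\xi=\int\theta|\lambda|\,d\mu-r(k-I_r).
\end{equation}

We claim that $I_r=k$. By (\ref{flux}), the series $\sum_j|\widehat\mu(0,j)|^2/j$ and $\sum_j|\widehat\mu(-kj,j)|^2/j$ converge. By Wiener's lemma, the laws of $y$ and $y-kx$ under $\mu$ have no atoms. The integral of $\PP_\delta$ over a unit interval of $\delta$ is $\mu\otimes\mu$. So for a.e.\ $\delta$, the events $y'=y$ and $y'=y-k\delta$ (mod 1) have $\PP_\delta$-probability zero. Outside these events, (\ref{dom}) is an equality. The claim now follows from (\ref{abs}).

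Let $r\to\infty$. The integral of $w$ in (\ref{flux}) tends to $1$ if $-kj<l<0$, to $\frac12$ if $l\in\{0,-kj\}$, and to $0$ otherwise. For all $i\in\Z$ and $r\ge1$ we have
$$\int_{ri}^{r(i+1)}w\le\frac{C}{1+i^2}\le C'\int_i^{i+1}w .$$
So the series is dominated by $C'$ times the convergent series for $r=1$. We obtain
\begin{equation}\label{general}
\int\theta|\lambda|\,d\mu=\sum_{j\ge1}\frac1j\Big(|\widehat\mu(0,j)|^2+2\sum_{0<l<kj}|\widehat\mu(-l,j)|^2+|\widehat\mu(-kj,j)|^2\Big).
\end{equation}

Let $\nu$ be the law of $y$ under $\mu$, and put
$$c_j=\int e(jy)\,d\nu,\qquad c_j'=\int e(jf(y))\,d\nu .$$
Then $|c_j|=|\widehat\mu(0,j)|$. By invariance, $|c_j'|=|\widehat\mu(-kj,j)|$. In case (R), the left side of (\ref{general}) vanishes. Then both $\nu$ and $f_*\nu$ are Lebesgue measure, so $f$ is a rotation. Hence (H) holds. For $\mu^u$ and $\mu^s$ we have $\theta=1/m$, and $\lambda$ has constant sign. So (\ref{general}) becomes (\ref{exact}).

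\subsection{Small perturbations}
Let $f(y)=y+\eta\sin2\pi y$ and $\mu=\mu^u$. Put
$$b=2\pi\eta,\qquad \Lambda=-\lambda(\mu^u)>0,\qquad Z=\Big(\sum_{j=1}^3|c_j|^2/j\Big)^{1/2}.$$
By (\ref{exact}),
\begin{equation}\label{ineq}
m\big(Z^2+|c_1'|^2\big)\le\Lambda .
\end{equation}
We expand $\log(1+b\cos2\pi y)$ to third order in $b$, and $e(y)e^{ib\sin2\pi y}$ to second order. Integrating against $\nu$, we get, with absolute constants,
$$\Lambda=\frac{b^2}4-b\operatorname{Re}c_1+O(b^2Z+b^4),\qquad c_1'=c_1-\frac b2+O(|b|Z+|b|^3).$$
Therefore
$$|c_1'|^2=|c_1|^2+\Lambda+O(|b|Z^2+b^2Z+b^4).$$
Since $m\ge1$, (\ref{ineq}) gives $Z^2=O(|b|Z^2+b^2Z+b^4)$. Hence $Z=O(b^2)$ for small $b$. It follows that both $\Lambda$ and $|c_1'|^2$ equal $b^2/4+O(|b|^3)=\pi^2\eta^2+O(|\eta|^3)$. Using (\ref{ineq}) once more, we get $m\le1+O(|b|)$. So $m=1$ for small $\eta\ne0$. This completes the proof of Theorem \ref{T4}. \qed

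\section{Miscellaneous}

Here we prove the two lemmas used in Section 5. The first is a finite difference version of G\aa rding's inequality. We keep track of the dependence on the order, since this is needed in the analytic case.

Let $V$ be a smooth vector field on $M$, with flow $\Theta^t$. Let $\cU^t\vf=(\det D\Theta^t)^{1/2}\vf\circ\Theta^t$, acting on real $L^2(M)$. For $\tau>0$ we write
$$\Delta B(t)=\frac{B(t+\tau)-B(t)}\tau,\qquad\nabla=\frac{\cU^\tau-1}\tau .$$

\begin{lemma}\label{garding}
Let $n\ge1$ and $0<\tau\le1/n$. Let $q$ be a smooth function on $[-1,1]\times M$ such that $q\ge c>0$ and
$$|V^i\partial_t^jq|\le c\,A^{i+j}\,i!\,j!\qquad\text{for }1\le i+j\le2n .$$
Then, for every $\psi\in L^2(M)$, the function $B(t)=\langle q(t,\cdot)\psi,\cU^t\psi\rangle$ satisfies
$$(-1)^n\Delta^{2n}B(-n\tau)\ge\frac c2\Big(\|\nabla^n\psi\|^2-(12nA)^{2n}\|\psi\|^2\Big).$$
\end{lemma}

\begin{proof}
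Assume $\|\psi\|=1$, and put $\Lambda=\|\nabla^n\psi\|^{1/n}$. The operator $\nabla$ is bounded and normal. By the spectral theorem and H\"older's inequality,
\begin{equation}\label{interp}
\|\nabla^i\psi\|\le\Lambda^i,\qquad0\le i\le n .
\end{equation}
Put $q_j=(\Delta^jq)(-n\tau,\cdot)$. The Leibniz rule for differences gives
$$\Delta^{2n}B(-n\tau)=\sum_{j=0}^{2n}\binom{2n}j\big\langle q_j\psi,\ \cU^{(j-n)\tau}\nabla^{2n-j}\psi\big\rangle .$$
We have $\nabla^*=-\cU^{-\tau}\nabla$. We also have $\nabla(g\vf)=g\nabla\vf+(\partial g)\,\cU^\tau\vf$, where $\partial g=(g\circ\Theta^\tau-g)/\tau$. So for $j\le n$, the $j$th scalar product equals
$$(-1)^{n-j}\big\langle\nabla^{n-j}(q_j\psi),\nabla^n\psi\big\rangle=(-1)^{n-j}\sum_{i=0}^{n-j}\binom{n-j}i\big\langle(\partial^iq_j)\,\cU^{i\tau}\nabla^{n-j-i}\psi,\nabla^n\psi\big\rangle .$$
We leave the terms with $j>n$ as they are, and give them the index $i=0$.

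The term $i=j=0$ contributes at least $c\Lambda^{2n}$ to $(-1)^n\Delta^{2n}B(-n\tau)$. Difference quotients are averages of derivatives, so in all other terms $|\partial^iq_j|\le cA^{i+j}i!j!$. By (\ref{interp}), the term with indices $(i,j)$, including its binomial coefficients, has modulus at most
$$c\,(2nA)^{i+j}\Lambda^{2n-i-j}.$$
There are at most $N+1\le2^N$ terms with $i+j=N$. Put $\Lambda_1=\max(\Lambda,12nA)$. The terms with $(i,j)\ne(0,0)$ then have total modulus at most
$$c\sum_{N=1}^{2n}(4nA)^N\Lambda^{2n-N}\le c\,\Lambda_1^{2n}\sum_{N\ge1}3^{-N}\le\frac c2\big(\Lambda^{2n}+(12nA)^{2n}\big).$$
This proves the lemma.
\end{proof}

The second lemma is a known type of statement: regularity along a spanning family of flows implies joint regularity. We derive it from the basic properties of the smooth and analytic wave front sets \cite[Sections 8.1, 8.2, 8.4, 8.5]{Ho}. These are subsets of $T^*M\setminus0$ which do not depend on the choice of smooth (respectively analytic) coordinates. They are unchanged under multiplication by a non-vanishing smooth (respectively analytic) function. They are empty exactly when the distribution is smooth (respectively analytic).

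\begin{lemma}\label{joint}
Let $V_1,\dots,V_N$ be smooth nowhere vanishing vector fields which span every tangent space of $M$, and put $L_i=V_i+\frac12\operatorname{div}V_i$. If $L_i^n\psi\in L^2(M)$ for all $i$ and all $n\ge0$, then $\psi$ is $C^\infty$. If moreover the fields are analytic and $\|L_i^n\psi\|\le C^{n+1}n^n$ for all $i$ and all $n\geq1$, then $\psi$ is analytic.
\end{lemma}

\begin{proof}
Fix $i$ and a point of $M$. Near this point, choose smooth (respectively analytic) coordinates $(t_0,\dots,t_d)$ in which $V_i=\partial_{t_0}$. Integration in $t_0$ gives a positive function $g$ of the same regularity such that $\partial_{t_0}(g\vf)=gL_i\vf$ for all $\vf$. Thus $\partial_{t_0}^n(g\psi)=gL_i^n\psi$.

Let $\chi$ be a smooth cutoff function supported in the chart. Then $|\xi_0|^n|\widehat{\chi g\psi}(\xi)|$ is bounded for every $n$. So the Fourier transform decays rapidly in each cone $|\xi_0|>\ve|\xi|$.

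In the analytic case we use cutoffs $\chi_n$, supported in a fixed compact set and equal to $1$ on a fixed neighborhood of the point, with $|\partial_{t_0}^j\chi_n|\le(C_1n)^j$ for $0\le j\le n$; see \cite[Section 1.4]{Ho}. The Leibniz rule gives
$$|\xi_0|^n\,|\widehat{\chi_ng\psi}(\xi)|\le C_2^{n+1}n^n .$$
In each cone $|\xi_0|>\ve|\xi|$, this is the estimate which defines the complement of the analytic wave front set.

In both cases, the wave front set of $\psi$ consists of covectors which annihilate $V_i$. This holds for every $i$. Since the fields span, the wave front set is empty.
\end{proof}

\end{document}
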